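\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{hyp}[theorem]{Hypothesis}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mE}{\mathbb E}
\newcommand{\bx}{\mathbf x}
\newcommand{\bX}{\mathbf X}
\newcommand{\cb}{\mathcal B}
\newcommand{\cj}{\mathcal J}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\len}{\operatorname{len}}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1: #2.}}

\begin{document}
\title{Weighted sums and rough paths for almost every clock}
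\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Young's theorem integrates a path of finite $p$-variation against a path of finite
$q$-variation when $1/p+1/q>1$. We show that $1/p+1/q>1/2$ is enough after a generic
affine change of time in each path. Under this condition, arbitrary weakly geometric
rough paths have a canonical joint lift for almost every choice of clocks, and the lift
depends continuously, in measure, on the individual paths. In particular, the
Coutin--Qian theorem holds for every continuous path of finite $p$-variation with $p<4$,
once its coordinates run on generic clocks. The threshold is sharp, and we determine the
largest possible Hausdorff dimension of the set of exceptional speeds. For weighted
random sums we obtain a transfer principle which needs neither a controlled weight nor
any assumption on the dependence between the weight and the summands.
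\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Given a partition $0=t_0<\dots<t_n=1$, real random variables $h^n_{t_kt_{k+1}}$ and a
random weight $y$, form the unweighted and weighted sums
\[
h^n(t)=\sum_{k<n:\ t_k<t}h^n_{t_kt_{k+1}}\quad(t\in\RR),\qquad
\cj(y;h^n)=\sum_{k=0}^{n-1}y(t_k)\,h^n_{t_kt_{k+1}} .
\]
Liu and Tindel \cite{LT} asked when a limit theorem $h^n\to h$ implies
$\cj(y;h^n)\to\int y\,dh$. It does when the regularities of $y$ and $h^n$ add up to more
than one \cite{Y,CNP}. Below this threshold a drift may appear, or the sums may diverge.
This is explained in \cite{LT} by expanding $y$ along a rough path $x$: the anomalies come
from iterated integrals that mix $x$ with $h^n$. Their question is thus part of a basic
one in rough path theory.

\smallskip\noindent
{\bf Problem 1.} Several rough signals are given, each with a sequence of approximations,
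and nothing is known about how they are related. When do the sums and iterated integrals
that mix the signals converge to a limit determined by the individual signals?

\smallskip
Below Young's threshold, the available answers are restricted in three ways.
(1) The limit theorems of \cite{LT} and their later developments \cite{LW,Liu,AN} require
structure on the weight, such as being controlled, and rely on mixed moment estimates
obtained by Gaussian analysis. The rough Breuer--Major theorem of \cite{EKP} also concerns
Gaussian functionals.
(2) The general constructions of canonical lifts use a martingale, Markov or Gaussian
structure \cite{FV}. The same holds for the joint lift of a rough path with Brownian motion
\cite{DOR}. For fractional Brownian motion (fBm), polygonal approximations converge exactly
when the Hurst index exceeds $\frac14$ \cite{CQ}, and there is no local lift otherwise
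\cite{CF,Han}.
(3) For arbitrary deterministic paths, lifts exist but involve arbitrary choices
\cite{LV}. Integration has no continuous extension to a Banach space carrying Wiener
measure \cite{Ly}, and there is no bounded, local, homogeneous L\'evy area on all
$\frac12$-H\"older paths \cite{CF}.

We prove that, down to half of Young's threshold, these obstructions are resonances which
disappear under almost every affine change of time. A \emph{clock} is a map
$\theta(t)=\la t+u$ with speed $\la>0$ and shift $u\in\RR$. For instance, $x\circ\theta$ is
the signal seen by a particle crossing a frozen medium $x$ at speed $\la$. We fix an
arbitrarily large $\Lambda\ge2$ and equip
\[
\Sigma=[\Lambda^{-1},\Lambda]\times\RR,\qquad
\Theta=[\Lambda^{-1},\Lambda]\times[-\Lambda,\Lambda]
\]
with Lebesgue measure. Set $[h]_\be=\sup_{0<r\le1}r^{-\be}|h(\cdot+r)-h|_{L^2(\RR)}$.
Our assumption on the sums contains no mixed estimate.

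\begin{hyp}\label{hyp:sums}
Let $\al\ge0$ and $0<\be\le\frac12$. The weight $y$ is a random element of the Sobolev
space $H^\al(\RR)$, the variables $[h^n]_\be$ are tight, and $(y,h^n)\to(y,h)$ in law in
$H^\al(\RR)\times L^2([0,2])$.
\end{hyp}

\begin{theorem}\label{thm:sums}
Assume Hypothesis \ref{hyp:sums} with $\al+\be\ge\frac12$. Then, as random functions of the
clock,
\[
\cj(y\circ\theta;h^n)\longrightarrow\int y(\la t+u)\,dh(t)
\qquad\text{in law in }L^2(\Sigma),
\]
where the integral is defined in Lemma \ref{lem:bil}. If $\al+\be<\frac12$, there are
deterministic $y$ and $h^n$ satisfying Hypothesis \ref{hyp:sums} for which the left side is
unbounded in $L^2(\Sigma)$.
\end{theorem}

For Breuer--Major sums, Theorem \ref{thm:sums} applies to every centered square integrable
function and every weight of positive Sobolev regularity, adapted or not. The limit is
always a conditional Wiener integral (Corollary \ref{cor:BM}).

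Our main result treats all iterated integrals at once. Fix $m\ge2$ and exponents
$\al_1,\dots,\al_m\in(0,\frac12]$, and let
\[
\si=\min_{i\ne j}(\al_i+\al_j),\qquad \al_*=\min_i\al_i,\qquad p>1/\al_* .
\]
A \emph{family} $\bx=(\bx_1,\dots,\bx_m)$ consists of weakly geometric $1/\al_i$-rough paths
$\bx_i$ over $\RR^{d_i}$, indexed by $\RR$ and constant on each side of a fixed compact
interval. Smoother paths are included by taking $\al_i=\frac12$. We write $\|\bx\|$ for the
largest of their variation norms and $d_\infty$ for the uniform distance between families.
The notation $\bx^n\to\bx$ means that $d_\infty(\bx^n,\bx)\to0$ and $\sup_n\|\bx^n\|<\infty$.
For clocks $\theta=(\theta_1,\dots,\theta_m)$, the underlying paths $x_i$ give the path
\[
X^\theta(t)=\big(x_1(\theta_1(t)),\dots,x_m(\theta_m(t))\big),\qquad t\in[0,1].
\]
Finally, $S(X)$ is the lift of a Lipschitz path $X$ by its iterated integrals, and $d_p$ is
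the $p$-variation rough path distance on $[0,1]$. Details are in Section \ref{sec:def}.

\begin{theorem}\label{thm:lift}
Assume $\si>\frac12$. To every family $\bx$ one can attach a geometric $p$-rough path
$\bX^\theta$, defined for almost every $\theta$, with the following properties.

\noindent(i) Its $i$-th block is $\bx_i\circ\theta_i$. For every sequence of Lipschitz
families $\bx^n\to\bx$, we have $d_p(S(X^{n,\theta}),\bX^\theta)\to0$ in measure on $\Theta^m$.

\noindent(ii) For each $R$ there are $K,c,c'>0$ such that, whenever
$\|\bx\|,\|\tilde\bx\|\le R$,
\[
\int_{\Theta^m}d_p(\bX^\theta,\tilde\bX^\theta)^c\,d\theta
\le K\,d_\infty(\bx,\tilde\bx)^{c'} .
\]

\noindent(iii) Let random families $\bx^n$ converge in law to $\bx$ for $d_\infty$, with
$\|\bx^n\|$ tight. Then the maps $\theta\mapsto\bX^{n,\theta}$ converge in law to
$\theta\mapsto\bX^\theta$, for the topology of convergence in measure.
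\end{theorem}

A scalar path has only one weakly geometric lift. When all $d_i=1$, the input of
Theorem \ref{thm:lift} is therefore just a continuous path in $\RR^m$, and its lift can be
computed from discrete samples. For a partition $\pi$ of $[0,1]$ with mesh $|\pi|$, let
$X^{\theta,\pi}$ be the polygonal interpolation of $X^\theta$ along $\pi$.

\begin{theorem}\label{thm:poly}
Assume $\si>\frac12$, and let the $x_i$ be continuous real paths of finite
$1/\al_i$-variation.

\noindent(i) As $|\pi|\to0$, we have $d_p(S(X^{\theta,\pi}),\bX^\theta)\to0$ in measure on
$\Theta^m$.

\noindent(ii) Suppose that each $x_i$ is $\al_i$-H\"older, that $0<\delta<\si-\frac12$, and that
$p>1/(\al_*-\delta)$. Then for some $K,c>0$ and all $\pi$,
\[
\int_{\Theta^m}d_p(S(X^{\theta,\pi}),\bX^\theta)^c\,d\theta\le K|\pi|^{c\delta}.
\]
Along the dyadic partitions the error is $O(2^{-n\delta})$ for almost every $\theta$.
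\end{theorem}

With a common exponent $\al$, the condition is $\al>\frac14$ and the rate is any number below
$2\al-\frac12$. These are the threshold of Coutin and Qian \cite{CQ} and the rate of Friz and
Riedel \cite{FR} for fBm.

The last theorem measures the set of resonances. Call a sequence of Lipschitz families
$\bx^n\to\bx$ \emph{fast} if $\sum_nd_\infty(\bx^n,\bx)^c<\infty$ for all $c>0$. Mollifications
of scalar H\"older paths at scale $2^{-n}$ are an example. Given such a sequence, let $E$ be
the set of speeds $(\la_1,\dots,\la_m)$ for which $S(X^{n,\theta})$ fails to converge in $d_p$
for a set of shifts of positive measure.

\begin{theorem}\label{thm:exc}
(i) If $\si>\frac12$, then $\dim_HE\le m+1-2\si$ for every fast sequence.

\noindent(ii) If $\frac12<\si<1$, equality holds for some $\al_i$-H\"older paths and some fast
sequence.

\noindent(iii) If $\si\le\frac12$, there are $\al_i$-H\"older paths and a fast sequence for
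which $E$ has nonempty interior and $S(X^{n,\theta})$ does not converge locally in measure.
\end{theorem}

For a common exponent, the exceptional speeds thus have codimension at least $4\al-1$, and
this is optimal for $\frac14<\al<\frac12$. The codimension falls from one at Young's exponent
to zero at that of Coutin and Qian. These results go beyond the work cited above in the
following respects.

\noindent(i) The signals are arbitrary. They may be deterministic, or even equal to one
another.

\noindent(ii) All approximations of the individual signals with bounded variation norms have
the same limit. No area anomaly between different signals survives.

\noindent(iii) For $q<4$, the solution of $dY=V(Y)\,dX^\theta$, viewed as a function of
$\theta$ up to null sets, depends continuously on the path $x$ in the uniform norm, on bounded
sets of $q$-variation. No enhancement of $x$ has to be supplied.

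\noindent(iv) For independent self-similar processes with stationary increments, Fubini's
theorem removes the clocks. The convergence results for fBm then follow with no Gaussian
estimate and no moment assumption (Corollary \ref{cor:ss}).

Outside the situation of (iv), we assert nothing at a prescribed clock. In particular the
corrections found in \cite{LT}, which concern the identity clock, are unaffected.

The proofs have two parts.

\noindent(a) Averaging over clocks gains half a derivative in $L^2$. This mechanism is
classical. It underlies the orthogonality relations for the affine group \cite{GM}, velocity
averaging \cite{GLPS}, and the projection and intersection theorems of fractal geometry
\cite{Fa1,Ma}. Our use of Frostman measures follows \cite{Fa1}, and the use of well
approximable numbers to show sharpness follows \cite{KM}.

\noindent(b) When $\si>\frac12$, every mixed iterated integral beyond the reach of Young's
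argument is a single integral, to which (a) applies. A similar reduction is used for the
third level of a Gaussian rough path in \cite[Chapter 15]{FV}. We have at most two moments
and no modulus of continuity, so we prove a Kolmogorov criterion suited to this case. It uses
the fact that two signals on independent clocks seldom make large moves at the same time.
We borrow rough paths with several exponents from \cite{LeV}, and the idea of increasing
$p$ to improve the rate from \cite{FR}.

Section \ref{sec:prel} contains the algebraic facts and the averaging estimates.
Theorems \ref{thm:sums} and \ref{thm:lift} are proved in Section \ref{sec:lim},
Theorem \ref{thm:poly} in Section \ref{sec:poly}, and Theorem \ref{thm:exc} in
Section \ref{sec:exc}.

\smallskip\noindent{\bf Notations:}
We write $V_\ga(f)=\sup(\sum_k|f(r_{k+1})-f(r_k)|^{1/\ga})^\ga$ for the $1/\ga$-variation of
$f$ on $\RR$, and $|f|_2$ for its norm in $L^2(\RR)$. Note that $V_\ga\le V_{\ga'}$ for
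$\ga\le\ga'$. The Fourier transform is $\hat f(\xi)=\int e^{-i\xi t}f(t)dt$, and
$\widehat{df}$ is that of the distributional derivative. For $I=[s,t]$ we write $|I|=t-s$ and
$X_I=X_{st}$. Constants $K,c>0$ may vary between occurrences. They depend on the exponents,
the dimensions, $\Lambda$, the fixed compact interval and the bounds named in each statement,
but never on a Lipschitz constant.

\section{Rough paths and clocks}\label{sec:prel}

\subsection{Definitions and algebraic properties}\label{sec:def}

Put $N=\lfloor p\rfloor$. Our alphabet is a disjoint union of $m$ \emph{blocks}, the $i$-th
of which labels the coordinates of $\RR^{d_i}$. A letter of block $i$ has weight $\al_i$, and
the weight $|w|$ of a word is the sum of the weights of its letters. All words have length
$\len w\le N$. A nonempty word is \emph{pure} if its letters belong to one block, and
\emph{mixed} otherwise.

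For a Lipschitz path $X$, let $X^w_{st}$ be the iterated integral indexed by $w$, and let
$S(X)=(X^w)_w$. For $s\le r\le t$ and a letter $a$ we have
\begin{equation}\label{eq:chen}
X^w_{st}=\sum_{w=w'w''}X^{w'}_{sr}X^{w''}_{rt},\qquad
X^{vav'}_{st}=\int_s^tX^v_{sr}X^{v'}_{rt}\,dX^a_r .
\end{equation}
The first identity is Chen's relation. The rough path distance is
\[
d_p(\bX,\tilde\bX)=\max_{w\neq\emptyset}\ \sup_\pi
\Big(\sum_{I\in\pi}|X^w_I-\tilde X^w_I|^{p/\len w}\Big)^{\len w/p}.
\]

\begin{Def}
A mixed word is \emph{simple} if it has the form $vav'$, where $a$ is a letter and each of
$v,v'$ is empty or is a pure word from a block other than that of $a$.
\end{Def}

\begin{lemma}\label{lem:words}
Every nonempty string of consecutive letters in a simple word is pure or simple. A simple
word has weight at least $\si$, and any other mixed word has weight at least $2\si$.
\end{lemma}

\begin{proof}
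Only the last claim needs an argument. A word using exactly two blocks, one of them only once,
is simple. So is a word of length three using three blocks. Any other mixed word either uses
two blocks at least twice each, or uses at least three blocks and has length at least four.
In both cases it contains two disjoint pairs of letters, each pair coming from two different
blocks.
\end{proof}

We use the following facts from \cite[Chapters 8--10]{FV}. A weakly geometric
$1/\al_i$-rough path extends uniquely to a continuous path of finite $1/\al_i$-variation in
the free nilpotent group $G^N(\RR^{d_i})$. The extension respects uniform convergence with
bounded variation norms. We always work with this extension, denote its coordinates by
$x^v_{st}$, and set
\[
d_\infty(\bx,\tilde\bx)=\max_{v\text{ pure}}\ \sup_{s<t}|x^v_{st}-\tilde x^v_{st}| .
\]
Every family is a limit of Lipschitz families with $\|\bx^n\|\le3\|\bx\|$, by geodesic
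approximation. The space of geometric $p$-rough paths is complete and separable. Lastly, for
vector fields of class $\mathrm{Lip}^\ga$ with $\ga>p$, the solution of a rough differential
equation is a locally Lipschitz function of the driver for $d_p$. Convergence statements for
lifts therefore pass to differential equations.

\begin{Def}
Let $\ep>0$ and $0<\delta<\al_*$. Two families are \emph{$(\ep,\delta)$-close with mass $R$}
if there are atomless measures $\varphi_i$ on $\RR$, of mass at most $R$, such that for every
pure word $v$ of block $i$ and every interval $U$,
\begin{equation}\label{eq:close}
|x^v_U|\vee|\tilde x^v_U|\le\varphi_i(U)^{|v|},\qquad
|x^v_U-\tilde x^v_U|\le\ep\,\varphi_i(U)^{|v|-\delta}.
\end{equation}
\end{Def}

\begin{lemma}\label{lem:close}
(i) Two distinct families of norm at most $R$ are $(\ep,\delta)$-close with mass $K$, where
$\ep=Kd_\infty(\bx,\tilde\bx)^{\delta/N}$.

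\noindent(ii) Assume \eqref{eq:close}, and let $r_0$ be the left end of $U$. On $U$, the
function $r\mapsto x^v_{r_0r}$ has supremum and $1/\al_i$-variation at most
$K\varphi_i(U)^{|v|}$. The function $r\mapsto x^v_{r_0r}-\tilde x^v_{r_0r}$ has supremum and
$1/(\al_i-\delta)$-variation at most $K\ep\varphi_i(U)^{|v|-\delta}$.
\end{lemma}

\begin{proof}
(i) Let $\varphi_i((-\infty,t])$ be a large multiple of the sum of the $1/\al_i$-th powers of
the variation norms of $\bx_i$ and $\tilde\bx_i$ on $(-\infty,t]$. This function is continuous,
and superadditivity gives the first bound in \eqref{eq:close}. The second follows by
interpolating between the bounds $d_\infty(\bx,\tilde\bx)$ and $2\varphi_i(U)^{|v|}$, since
$|v|\le N$ and $d_\infty(\bx,\tilde\bx)\le K$.

(ii) The increment of the first function over $[r,r']$ is the sum of
$x^{v_1}_{r_0r}x^{v_2}_{rr'}$ over $v=v_1v_2$ with $v_2$ nonempty. It is at most
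$K\varphi_i(U)^{|v|-\al_i}\varphi_i([r,r'])^{\al_i}$. Subtracting the same formula for
$\tilde\bx$ bounds the increment of the second function by
$K\ep\varphi_i(U)^{|v|-\al_i}\varphi_i([r,r'])^{\al_i-\delta}$. Now sum over a partition.
\end{proof}

\subsection{Averaged integrals}

In this subsection every function is constant on each side of an interval of bounded length,
except for the weight $y$.

\begin{lemma}\label{lem:sob}
Let $0<\ga\le\frac12$, and let $f$ be constant on each side of an interval of length $\ell$.

\noindent(i) For $r>0$, $|f(\cdot+r)-f|_2\le V_\ga(f)\,r^\ga(\ell+r)^{1/2-\ga}$.

\noindent(ii) For $A\ge1$, $\int_{|\xi|\le A}|\widehat{df}|^2d\xi\le K[f]_\ga^2A^{2-2\ga}$.

\noindent(iii) If $f$ vanishes outside the interval and $0\le b<\ga$, then
\[
|f|_{H^b}\le K|f|_2^{1-b/\ga}\big(V_\ga(f)\ell^{1/2-\ga}\big)^{b/\ga}
\le KV_\ga(f)\,\ell^{1/2-b}.
\]
\end{lemma}

\begin{proof}
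Splitting $\RR$ into progressions of step $r$ gives
$\int|f(t+r)-f(t)|^{1/\ga}dt\le rV_\ga(f)^{1/\ga}$, and H\"older's inequality yields (i).
The Fourier transform of $f(\cdot+r)-f$ is $\widehat{df}(\xi)(e^{ir\xi}-1)/(i\xi)$.
Plancherel's identity with $r=1/A$ then gives (ii).

For (iii), put $D=V_\ga(f)\ell^{1/2-\ga}$. We have $|f|_2\le D\ell^\ga$. Using this for
$r>\ell$ and (i) for $r\le\ell$, we get $[f]_\ga\le2D$. Summing (ii) over dyadic annuli shows
that $|f|_{H^b}^2\le KA^{2b}|f|_2^2+KD^2A^{2b-2\ga}$ for all $A\ge1$. Choose $A$ comparable to
$(D/|f|_2)^{1/\ga}$.
\end{proof}

\begin{lemma}\label{lem:bil}
Let $0<\be\le\frac12$, $y\in H^{1/2-\be}(\RR)$ and $[h]_\be<\infty$. Define
$B(y,h)(\la,u)=\int y(\la t+u)dh(t)$ as the function whose Fourier transform in $u$ is
$\hat y(\xi)\widehat{dh}(-\la\xi)$. Then
\begin{equation}\label{eq:bil}
|B(y,h)|_{L^2(\Sigma)}\le K|y|_{H^{1/2-\be}}[h]_\be .
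\end{equation}
If $h$ has bounded variation, $B(y,h)$ is almost everywhere the Stieltjes integral, and the
function $\theta\mapsto\int y\,d(h\circ\theta)$ satisfies the same bound.
\end{lemma}

\begin{proof}
By Plancherel's identity,
\begin{equation}\label{eq:planch}
|B(y,h)|^2_{L^2(\Sigma)}=\frac1{2\pi}\int|\hat y(\xi)|^2M_h(\xi)\,d\xi,\qquad
M_h(\xi)=\int_{1/\Lambda}^\Lambda|\widehat{dh}(-\la\xi)|^2d\la .
\end{equation}
For $|\xi|\ge1$, a change of variable and Lemma \ref{lem:sob}(ii) give
$M_h(\xi)\le K[h]^2_\be|\xi|^{1-2\be}$. For $|\xi|\le1$ we use
\[
\sup_{|\zeta|\le\Lambda}|\widehat{dh}(\zeta)|\le K|h(\cdot+1/\Lambda)-h|_{L^1}\le K[h]_\be .
\]
This proves \eqref{eq:bil}. The identification with the Stieltjes integral follows from
Fubini's theorem. Finally $\int y\,d(h\circ\theta)=\int y\circ\theta^{-1}dh$, and inversion of
clocks is an involution of $\Sigma$ with bounded Jacobian.
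\end{proof}

To treat Theorems \ref{thm:lift} and \ref{thm:exc} together, we allow the vector of speeds to
have a singular distribution.

\begin{hyp}\label{hyp:mu}
The measure $\mu$ is a probability on $[\Lambda^{-1},\Lambda]^m$. There are $\kappa\in(0,1]$
and $C$ such that $\mu\{\la:|\la\cdot\xi|\le r|\xi|\}\le Cr^\kappa$ for all $r>0$ and
$\xi\in\RR^m\setminus\{0\}$.
\end{hyp}

Normalized Lebesgue measure satisfies this with $\kappa=1$.

\begin{lemma}\label{lem:multi}
Assume Hypothesis \ref{hyp:mu}, and let $\be,\ga\in(0,\frac12]$ satisfy
$\be+\ga>1-\frac\kappa2$. Let $\cb\subset\{1,\dots,m\}$ contain $j$ and at least one other
index. Suppose that $f_j$ is Lipschitz and constant on each side of $[0,\Lambda+1]$, and that
the other $f_i$, $i\in\cb$, vanish outside this interval. Then
\[
F(\la,u)=\int_0^1\prod_{i\in\cb\setminus\{j\}}f_i(\la_ir+u_i)\ d_rf_j(\la_jr+u_j)
\]
has norm at most $KV_\be(f_j)\prod_{i\ne j}V_\ga(f_i)$ in $L^2(\mu\otimes du)$, where $u$ ranges
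over $\RR^\cb$.
\end{lemma}

\begin{proof}
Taking the Fourier transform in $u$, we bound the squared norm by
\[
K\int_{\RR^\cb}|\widehat{df_j}(\xi_j)|^2\prod_{i\ne j}|\hat f_i(\xi_i)|^2\,M(\xi)\,d\xi,
\qquad M(\xi)=\int1\wedge|\la\cdot\xi|^{-2}\,\mu(d\la).
\]
A dyadic decomposition of $|\la\cdot\xi|$ gives $M(\xi)\le K(1+|\xi|)^{-\kappa}$. Put
$A=1+\sum_{i\ne j}|\xi_i|$. If $|\xi_j|\ge2\Lambda^2A$, then
$|\la\cdot\xi|\ge|\xi_j|/(2\Lambda)$ for every $\la$, and so $M(\xi)\le K|\xi_j|^{-2}$.
Parts (i) and (ii) of Lemma \ref{lem:sob} now give
\[
\int|\widehat{df_j}(\xi_j)|^2M(\xi)\,d\xi_j
\le KV_\be(f_j)^2\big(A^{2-2\be-\kappa}+A^{-2\be}\big)\le KV_\be(f_j)^2A^{2b},
\]
where $b=1-\be-\frac\kappa2\in[0,\ga)$. Since $A^{2b}\le K\prod_{i\ne j}(1+\xi_i^2)^b$, the
remaining integral is at most $K\prod_{i\neq j}|f_i|^2_{H^b}$. Lemma \ref{lem:sob}(iii) concludes
the proof.
\end{proof}

\section{Limit theorems}\label{sec:lim}

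We twice use the following form of the continuous mapping theorem.

\begin{lemma}\label{lem:map}
Let $F_1\subset F_2\subset\cdots$ be closed subsets of a metric space. Let $\Psi$ map their
union to a metric space and be continuous on each $F_R$. If $\zeta_n\to\zeta$ in law and
$\sup_nP(\zeta_n\notin F_R)\to0$ as $R\to\infty$, then $\Psi(\zeta_n)\to\Psi(\zeta)$ in law.
\end{lemma}

\begin{proof}
By the portmanteau theorem, $\zeta$ belongs to the union almost surely. For closed $C$, the set
$F_R\cap\Psi^{-1}(C)$ is closed. Hence
\[
\limsup_nP(\Psi(\zeta_n)\in C)\le P(\Psi(\zeta)\in C)+\sup_nP(\zeta_n\notin F_R),
\]
and we let $R\to\infty$.
\end{proof}

\subsection{Weighted sums}

\begin{proof}[Proof of Theorem \ref{thm:sums}]
We regard the functions that vanish on $(-\infty,0)$ and are constant on $(1,\infty)$ as a closed
subspace of $L^2([0,2])$. Since $dh^n$ has mass $h^n_{t_kt_{k+1}}$ at $t_k$, the weighted sum
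equals $B(y,h^n)$. By Lemma \ref{lem:map}, it suffices to show that $B$ is continuous on each
closed set $\{(y,h):[h]_\be\le R\}$.

Let $(y_k,h_k)\to(y,h)$ in this set. Then $B(y_k-y,h_k)\to0$ by \eqref{eq:bil}. Moreover
$\widehat{dh_k}\to\widehat{dh}$ locally uniformly. Thus $M_{h_k-h}\to0$ pointwise, while
$M_{h_k-h}(\xi)\le KR^2(1+|\xi|)^{1-2\be}$. Dominated convergence in \eqref{eq:planch} gives
$B(y,h_k-h)\to0$.

For the last assertion take $t_k=k/n$ and $h^n_{t_kt_{k+1}}=(-1)^kn^{-\be}$. Then $h^n\to0$
uniformly and $V_\be(h^n)\le1$, so $[h^n]_\be\le K$. If $|\zeta\pm\pi n|\le1$, then
$|\widehat{dh^n}(\zeta)|\ge n^{1-\be}\cos1$. Hence $M_{h^n}(\xi)\ge cn^{1-2\be}$ for
$|\xi\pm\pi n|\le1$. The operators $B(\cdot,h^n):H^\al\to L^2(\Sigma)$ therefore have norm at least
$cn^{1/2-\al-\be}$. The uniform boundedness principle provides $y$.
\end{proof}

Hypothesis \ref{hyp:sums} follows from the assumptions that \cite{LT} places on the unweighted
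sums alone.

\begin{prop}\label{prop:check}
Let $t_k=k/n$ and $0<\be'\le\frac12$. Suppose that
$\mE|h^n(t)-h^n(s)|^2\le K|t-s|^{2\be'}$ for grid points $s,t$. Suppose also that, for some
process $x$, the finite dimensional distributions of $(x,h^n)$ converge to those of $(x,h)$,
with $h$ continuous. Then Hypothesis \ref{hyp:sums} holds for every $\be<\be'$ and every
$x$-measurable random element $y$ of $H^\al(\RR)$.
\end{prop}

\begin{proof}
We have $\mE|h^n(\cdot+r)-h^n|_2^2\le Kr^{2\be'}$ for $r\le1$. This is immediate when $r\ge1/n$,
and for $r<1/n$ the left side is at most $Krn^{1-2\be'}$. The triangle inequality along the
binary expansion of $r$ now gives
\[
\mE[h^n]_\be^2\le K\sum_{l\ge0}2^{2l\be}\,\mE|h^n(\cdot+2^{-l})-h^n|_2^2\le K .
\]
Next, $y$ is a limit in probability of continuous functions of finitely many values of $x$.
Hence the finite dimensional distributions of $h^n$ converge jointly with $y$. Replacing $h^n$
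or $h$ by the step function built from its values on a grid of mesh $r$ changes it by at most
$K(r+1/n)^{\be'}$ in $L^2(\Omega\times[0,2])$. Let $n\to\infty$ and then $r\to0$.
\end{proof}

\begin{cor}\label{cor:BM}
Let $x$ be a fBm with Hurst index $\nu<\frac12$. Let $f$ be centered and square integrable for
the standard Gaussian measure, and let $y$ be any $x$-measurable random element of $H^\al(\RR)$
with $\al>0$. Then, in law in $L^2(\Sigma)$,
\[
\frac1{\sqrt n}\sum_{k=0}^{n-1}y\Big(\frac{\la k}n+u\Big)
f\big(n^\nu(x_{(k+1)/n}-x_{k/n})\big)\longrightarrow\si_f\int_0^1y(\la t+u)\,dW_t .
\]
Here $\si_f^2$ is the Breuer--Major variance, and $W$ is a Brownian motion independent of $x$.
\end{cor}

\begin{proof}
The correlations of the increments of $x$ are absolutely summable, which gives the moment bound
of Proposition \ref{prop:check} with $\be'=\frac12$. The Breuer--Major theorem, in its joint form,
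states that the finite dimensional distributions of $(x,h^n)$ converge to those of $(x,\si_fW)$;
see \cite{BM} and \cite[Chapters 6 and 7]{NP}. Apply Theorem \ref{thm:sums} with $\be<\frac12$
close to $\frac12$. For a mollified weight, $B(y,W)$ is the conditional Wiener integral by
integration by parts. The identity passes to the limit by \eqref{eq:bil} and the conditional
It\^o isometry.
\end{proof}

\begin{remark}
At the identity clock, with a suitable controlled weight and a function of Hermite rank
$d<1/(2\nu)$, these sums grow like $n^{1/2-\nu d}$ \cite{LT}. Corollary \ref{cor:BM} shows that
they converge in law if the clock is drawn independently from any density, however concentrated
near the identity.
\end{remark}

\subsection{A Kolmogorov criterion}

Fix $\ep>0$, $0<\delta<\si-\frac12$ and $p>1/(\al_*-\delta)$. Note that $\delta<\al_*$, since
$\si\le\al_*+\frac12$. For two Lipschitz paths $X,\tilde X$ on $[0,1]$ and $e\in\{0,1\}$, set
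\[
Z^{w,0}_I=|X^w_I|\vee|\tilde X^w_I|,\qquad
Z^{w,1}_I=\ep^{-1}|X^w_I-\tilde X^w_I|,\qquad |w|_e=|w|-e\delta .
\]
If $I$ is cut into consecutive intervals $I_1,\dots,I_L$, Chen's relation gives
\begin{equation}\label{eq:Zchen}
Z^{w,e}_I\le\sum_{w=w_1\cdots w_L}\ \sum_{e_1+\dots+e_L=e}\ \prod_{l=1}^LZ^{w_l,e_l}_{I_l}.
\end{equation}
Empty words are allowed, with $Z^{\emptyset,0}=1$ and $Z^{\emptyset,1}=0$. There are at most
$NL^N$ nonzero terms, each containing at most $N$ nonempty words.

\begin{prop}\label{prop:kol}
Let $X,\tilde X$ be random Lipschitz paths, and let $\omega_1,\dots,\omega_m$ be random atomless
measures on $[0,1]$ of mass at most $R$. Assume that for some $\eta>0$, all intervals $I$ and
$e\in\{0,1\}$:

\noindent(a) $Z^{v,e}_I\le R\,\omega_i(I)^{|v|_e}$ for pure words $v$ of block $i$;

\noindent(b) $\mE[\omega_i(I)\omega_k(I)]\le R|I|^2$ for $i\ne k$;

\noindent(c) $\mE[(Z^{w,e}_I)^{(1+\eta)/|w|_e}]\le R|I|^{1+\eta}$ for simple words $w$.

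\noindent Then $\mE\,d_p(S(X),S(\tilde X))^c\le K\ep^c$ for some $c\in(0,1]$.
\end{prop}

\begin{proof}
Choose $\tau<1$ such that $\tau(2\si-\delta)>1$ and $\tau(\al_*-\delta)\ge1/p$. By Jensen's
inequality we may decrease $\eta$, so we assume $\eta\le1$ and $\tau_1:=1/(1+\eta)>\tau$.

\step1{A random control}
For a dyadic interval $I$ put
\[
A_I=\sum_{w\text{ simple}}\sum_e(Z^{w,e}_I)^{1/|w|_e}
+\sum_{i\ne k}\big(\omega_i(I)\omega_k(I)\big)^{1/2}.
\]
By (b) and (c), $\mE A_I^{1+\eta}\le K|I|^{1+\eta}$. Define the atomless measure
\[
\omega(dt)=dt+\sum_i\omega_i(dt)
+\sum_{I\text{ dyadic}}|I|^{-\eta/2}A_I^{1+\eta}\,\frac{\mathbf 1_I(t)}{|I|}\,dt .
\]
Its mass $T\ge1$ satisfies $\mE T\le K$. We write $G$ for any quantity of the form $KT^K$, and
we set $z(I)=\omega(I)/T\le1$. For dyadic $I$, the definition of $\omega$ gives
\begin{equation}\label{eq:dyad}
A_I\le Gz(I)^{\tau_1},\qquad A_I\le G|I|^{\eta/4}.
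\end{equation}
We shall prove that for all nonempty words and all intervals,
\begin{equation}\label{eq:goal}
Z^{w,e}_I\le G\,z(I)^{\tau|w|_e}.
\end{equation}
For pure words this follows from (a), even with $\tau$ replaced by $1$.

\step2{Short end intervals}
Let $s_n=2^{-n}\lceil2^ns\rceil$ and $t_n=2^{-n}\lfloor2^nt\rfloor$. We claim that there is
$c_0>0$ such that, for simple $w$,
\begin{equation}\label{eq:tip}
Z^{w,e}_{ss_n}+Z^{w,e}_{t_nt}\le G2^{-c_0n}.
\end{equation}
We bound the first term by induction on $\len w$; the second is symmetric. For $l>n$, the interval
$[s_l,s_{l-1}]$ is a point or a dyadic interval of length $2^{-l}$. Also $[s,s_{l-1}]$ lies in a
dyadic interval $I$ of length $2^{1-l}$. Cut $[s,s_{l-1}]$ at $s_l$ and apply \eqref{eq:Zchen}.

Consider a term other than $Z^{w,e}_{ss_l}$. By Lemma \ref{lem:words}, its words are pure or
simple. A pure factor is at most $K$. A simple factor is at most $G2^{-cl}$: on $[s_l,s_{l-1}]$
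this follows from \eqref{eq:dyad}, and on $[s,s_l]$ from the induction hypothesis. If there is no
simple factor, the term is a product of two pure factors from different blocks $i,k$. It is then
at most $K(\omega_i(I)\omega_k(I))^{\al_*-\delta}\le G2^{-cl}$, again by \eqref{eq:dyad}. Hence
\[
Z^{w,e}_{ss_{l-1}}\le Z^{w,e}_{ss_l}+G2^{-cl}.
\]
Since the paths are Lipschitz, $Z^{w,e}_{ss_l}\to0$. Summing over $l>n$ proves \eqref{eq:tip}.

\step3{Simple words}
Let $s<t$ and $z=z([s,t])$. Let $n\ge0$ be the least integer with $2^{-c_0n}\le z^N$, so that
$n\le K(1+|\log z|)$. If $[s,t]$ meets $2^{-n}\ZZ$, it is the union of $[s,s_n]$, $[t_n,t]$ and at
most $2n+1$ dyadic intervals. Otherwise, let $n'>n$ be the first level at which it contains a
dyadic point. That point is unique, so $[s,t]=[s,s_{n'}]\cup[t_{n'},t]$.

Let $w'$ be a nonempty string of consecutive letters of $w$. By (a), \eqref{eq:dyad} and
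\eqref{eq:tip}, we have $Z^{w',e'}\le Gz^{\tau_1|w'|_{e'}}$ on each of these pieces. Then
\eqref{eq:Zchen} gives
\[
Z^{w,e}_{st}\le G(1+|\log z|)^Nz^{\tau_1|w|_e}\le Gz^{\tau|w|_e}.
\]

\step4{The other mixed words}
We again use induction on the length. By Lemma \ref{lem:words},
$\vartheta:=\tau|w|_e\ge\tau(2\si-\delta)>1$. The induction hypothesis and \eqref{eq:Zchen} give
\[
Z^{w,e}_{st}\le Z^{w,e}_{sr}+Z^{w,e}_{rt}+Gz([s,t])^\vartheta,\qquad s\le r\le t .
\]
Bisect $[s,t]$ repeatedly into parts of equal $\omega$-mass. The errors add up to at most
$Gz([s,t])^\vartheta\sum_{l\ge0}2^{l(1-\vartheta)}$. The mesh tends to zero because $\omega$
dominates Lebesgue measure. The sum of $Z^{w,e}$ over the parts therefore tends to zero, since the
paths are Lipschitz and $\len w\ge2$. This completes the proof of \eqref{eq:goal}.

\step5{Conclusion}
We have $\tau|w|_1\ge\tau(\al_*-\delta)\len w\ge\len w/p$, and $z$ is a probability measure. Thus
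\eqref{eq:goal} gives $d_p(S(X),S(\tilde X))\le KT^K\ep$. Take $c=1/K$ and use $\mE T\le K$.
\end{proof}

\subsection{Joint lifts}

In this subsection $\mE$ denotes integration over the clocks. The vector of speeds has law $\mu$,
and the shifts are independent of it, independent of one another, and uniform on
$[-\Lambda,\Lambda]$.

\begin{prop}\label{prop:stab}
Assume Hypothesis \ref{hyp:mu}. Let $0<\delta<\si-1+\frac\kappa2$ and $p>1/(\al_*-\delta)$. If two
Lipschitz families are $(\ep,\delta)$-close with mass $R$, then
\[
\mE\,d_p(S(X^\theta),S(\tilde X^\theta))^c\le K\ep^c .
\]
\end{prop}

\begin{proof}
We apply Proposition \ref{prop:kol} with $\omega_i(I)=\varphi_i(\theta_i(I))$. Condition (a) is
\eqref{eq:close}. Condition (b) holds because the shifts are independent and
$\int_\RR\omega_i(I)du_i\le\Lambda R|I|$.

To check (c), fix $I=[s,t]$ of length $\ell$ and a simple word $w=vav'$ with $a$ in block $j$. Let
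$\cb$ be the set of blocks occurring in $w$, and put $\ga_j=\min_{i\ne j}\al_i$.

\step1{Localization}
For $k\in\ZZ^\cb$, let $C_k$ be the event that $\theta_i(s)\in[k_i\ell,(k_i+1)\ell)$ for all
$i\in\cb$. It is empty unless $|k_i|\le K/\ell$ for all $i$. On $C_k$ we have
\[
\theta_i(I)\subset U_i:=[r_i,r_i+(\Lambda+1)\ell],\qquad r_i=k_i\ell .
\]
In the group $G^N(\RR^{d_i})$, the increment over $[r,r']\subset U_i$ is the inverse of the
increment over $[r_i,r]$ times the increment over $[r_i,r']$. A coordinate of an inverse is, up to
sign, the coordinate indexed by the reversed word. Hence, for a pure word $v_0$ of block $i$,
$x^{v_0}_{rr'}$ is a sum of products $\pm x^{v_1}_{r_ir}x^{v_2}_{r_ir'}$ with $|v_1|+|v_2|=|v_0|$.

Insert this in the second identity of \eqref{eq:chen}. On $C_k$, the coordinate $X^w_I$ becomes a
sum of a bounded number of terms
\begin{equation}\label{eq:term}
D(\theta)\int_I\prod_{i\in\cb\setminus\{j\}}f_i(\theta_i(r))\ d_rf_j(\theta_j(r)).
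\end{equation}
Here $f_j$ is $x^a_{r_j\,\cdot}$, extended by constants outside $U_j$. Each other $f_i$ is
$\mathbf 1_{U_i}$ times a possibly empty product of functions $x^{v_1}_{r_i\,\cdot}$. The factor
$D$ is a signed product of such functions evaluated at $\theta_i(s)$ or $\theta_i(t)$. For given
$k$, the functions $f_i$ do not depend on the clocks.

The same expansion holds for $\tilde X^w_I$. By telescoping, $X^w_I-\tilde X^w_I$ is a sum of terms
\eqref{eq:term} in which exactly one factor is a difference $x^{v_1}-\tilde x^{v_1}$. By
Lemma \ref{lem:close}(ii), each term in the expansions defining $Z^{w,e}_I$ satisfies
\[
\sup_{C_k}|D|\ V_\be(f_j)\prod_{i\ne j}V_\ga(f_i)
\le K\ep^e\prod_{i\in\cb}\varphi_i(U_i)^{n_i},
\qquad n_i\ge\al_*-\delta,\quad\sum_{i\in\cb}n_i=|w|_e .
\]
We take $(\be,\ga)=(\al_j-\delta,\ga_j)$ if the difference falls on $f_j$, and
$(\be,\ga)=(\al_j,\ga_j-\delta)$ otherwise. In both cases $\be+\ga\ge\si-\delta>1-\frac\kappa2$.
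The exponents $n_i$ depend on the term but not on $k$.

\step2{Summation}
Put $q=(1+\eta)/|w|_e$. We have $|w|_e\ge\si-\delta>\frac12$. Since $\cb$ has at least two
elements, we also have $n_i\le|w|_e-(\al_*-\delta)$. So for small $\eta$ we have $q\le2$ and
$qn_i\le1$, for all words and terms.

For fixed speeds, change variables to $u_i'=(\theta_i(s)-r_i)/\ell\in[0,1)$. Then
$\theta_i(s+\ell r)=r_i+\ell(\la_ir+u_i')$. Variation norms are invariant under this rescaling.
By Lemma \ref{lem:multi} and H\"older's inequality, the $q$-th moment of \eqref{eq:term} on $C_k$ is
at most
\[
K\ep^{eq}\prod_{i\in\cb}\big(\ell\,\varphi_i(U_i)^{qn_i}\big).
\]
Each $k_i$ takes at most $K/\ell$ values, and $\sum_{k_i}\varphi_i(U_i)\le K$. Concavity gives
$\ell\sum_{k_i}\varphi_i(U_i)^{qn_i}\le K\ell^{qn_i}$. Summing over $k$ and over the terms, we obtain
$\mE(Z^{w,e}_I)^q\le K\ell^{q|w|_e}=K\ell^{1+\eta}$, which is (c).
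\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Let $\mu$ be normalized Lebesgue measure. Choose $\delta<\si-\frac12$ so small that
$p>1/(\al_*-\delta)$. Proposition \ref{prop:stab} and Lemma \ref{lem:close}(i) prove (ii) for
Lipschitz families, with $\bX^\theta=S(X^\theta)$.

If Lipschitz families $\bx^n$ converge to $\bx$, their lifts are therefore Cauchy in measure. We call
the limit $\bX^\theta$. Interlacing two sequences shows that it does not depend on the approximation.
Since $\Lambda$ is arbitrary, it is defined for almost all clocks. Its pure coordinates are those of
$\bx_i\circ\theta_i$. This proves (i).

Geodesic approximation and Fatou's lemma extend (ii) to all families. Part (iii) follows from (ii) and
Lemma \ref{lem:map}, because the sets $\{\|\bx\|\le R\}$ are closed for $d_\infty$.
\end{proof}

\begin{remark}
Part (iii) is a transfer principle for differential equations. Let $\bx_1$ be a random rough path of
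any roughness. Let $x^n_2$ be interpolated scalar sums which converge in law jointly with $\bx_1$ and
have tight $q$-variation norms for every $q>2$. Taking $\al_2$ close to $\frac12$ ensures
$\si>\frac12$. Equations driven by both signals then converge in law, as functions of the clocks, with
no correction term.
\end{remark}

\section{Polygonal approximations}\label{sec:poly}

All blocks are now scalar. The path $x_i$ is sampled at the points $\theta_i(t_k)$, which depend on the
clock, so Proposition \ref{prop:stab} does not apply. Instead we freeze all clocks but one.

\subsection{Deterministic paths}

\begin{lemma}\label{lem:grid}
Let $x$ be a real Lipschitz path, constant on each side of the fixed compact interval, with
$V_\be(x)\le R$. Let $\be,\ga\in(0,\frac12]$ satisfy $\be+\ga>\frac12$. Put $Y=x\circ\theta$, and let
$Y^\pi$ be its polygonal interpolation. If $f$ vanishes outside an interval $I\subset[0,1]$ of length
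$\ell$, and $\ell'=\ell\wedge|\pi|$, then
\begin{align}
\Big|\int f\,dY\Big|_{L^2(\Theta)}&\le KV_\ga(f)\,\ell^\be,\label{eq:g1}\\
\Big|\int f\,d(Y^\pi-Y)\Big|_{L^2(\Theta)}
&\le KV_\ga(f)\,\ell^\be(\ell'/\ell)^{\be+\ga-1/2}.\label{eq:g2}
\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:g1} follows from Lemmas \ref{lem:bil} and \ref{lem:sob} with $b=\frac12-\be$.
For \eqref{eq:g2}, assume $V_\ga(f)=1$. Split $I$ into the union $I^\circ$ of the cells of $\pi$ that
it contains, and at most two end pieces.

An end piece $I'$ lies in a cell $C$ and has length at most $\ell'$. By \eqref{eq:g1},
$\int_{I'}f\,dY$ has norm at most $K|I'|^\be$, and $Y_C$ has norm at most $K|C|^\be$. Thus
$\int_{I'}f\,dY^\pi$ has norm at most $K|I'||C|^{\be-1}\le K|I'|^\be$. These bounds suffice because
$\be+\ga-\frac12\le\be$.

Let $\bar f$ be the function equal on each cell to the average of $f$. Then
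$\int_{I^\circ}f\,d(Y^\pi-Y)=\int g\,dY$ with $g=(\bar f-f)\mathbf 1_{I^\circ}$. The function $\bar f$
is the average over $r\in(0,1)$ of the step functions with values $f(t_k+r(t_{k+1}-t_k))$, so
$V_\ga(g)\le K$. Bounding $|g|$ on each cell by the oscillation of $f$ gives
$\int|g|^{1/\ga}\le\ell'$. Hence $|g|_2\le(\ell')^\ga\ell^{1/2-\ga}$. By Lemma \ref{lem:sob}(iii),
\[
|g|_{H^b}\le K(\ell')^{\ga-b}\ell^{1/2-\ga}=K\ell^\be(\ell'/\ell)^{\be+\ga-1/2},
\]
and Lemma \ref{lem:bil} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Let $0<\delta<\si-\frac12$ satisfy $p>1/(\al_*-\delta)$. Choose atomless measures $\varphi_i$ of mass
at most $R$ with $|x_i(t)-x_i(s)|\le\varphi_i([s,t])^{\al_i}$, and set
\[
\ep=\Big(|\pi|+\max_i\sup_{|U|\le\Lambda|\pi|}\varphi_i(U)\Big)^\delta .
\]
With $\mE$ denoting the average over $\Theta^m$, we prove that
\begin{equation}\label{eq:poly}
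\mE\,d_p(S(X^{\theta,\pi}),\bX^\theta)^c\le K\ep^c .
\end{equation}

\step1{Reduction to Lipschitz paths}
Convolve $x_i$ and $\varphi_i$ with the same smooth probability kernel of small support. By Jensen's
inequality the bound on the increments is preserved, and neither $R$ nor $\ep$ increases. As the kernel
shrinks, the lifts of the polygons converge for every $\theta$, and the lifts of the paths converge in
measure by Theorem \ref{thm:lift}. By Fatou's lemma we may assume that the $x_i$ are Lipschitz. We apply
Proposition \ref{prop:kol} to $X=X^{\theta,\pi}$ and $\tilde X=X^\theta$.

\step2{Conditions (a) and (b)}
Let $\omega_i'(I)=\varphi_i(\theta_i(I))$. Let $\omega_i''$ spread the mass $\omega_i'(C)$ uniformly over
each cell $C$ of $\pi$, and put $\omega_i=\omega_i'+\omega_i''$. This measure depends only on $\theta_i$
and satisfies $\mE\,\omega_i(I)\le K|I|$, which gives (b). Splitting $I$ as in Lemma \ref{lem:grid} gives
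$|X^i_I|\le3\omega_i(I)^{\al_i}$. Since $\sup|X^i-\tilde X^i|\le\ep^{\al_i/\delta}$, we also have
\[
|X^i_I-\tilde X^i_I|\le\min\big(4\omega_i(I)^{\al_i},2\ep^{\al_i/\delta}\big)
\le4\ep\,\omega_i(I)^{\al_i-\delta}.
\]
Pure coordinates are of the form $(X^i_I)^k/k!$, so (a) follows.

\step3{Condition (c)}
Let $w=vav'$ be simple with $a$ in block $j$, and let $I=[s,t]$ have length $\ell$. Put
$g(r)=X^v_{sr}X^{v'}_{rt}\mathbf 1_I(r)$, and define $\tilde g$ in the same way. Neither function depends
on $\theta_j$. With $\ga_j=\min_{i\ne j}\al_i$ and $\bar\omega=\sum_{i\ne j}\omega_i(I)$, Step 2 gives
\[
V_{\ga_j}(g)+V_{\ga_j}(\tilde g)\le K\bar\omega^{|w|-\al_j},\qquad
V_{\ga_j-\delta}(g-\tilde g)\le K\ep\,\bar\omega^{|w|-\al_j-\delta}.
\]
By \eqref{eq:chen}, $X^w_I=\int g\,dX^j$ and
\[
X^w_I-\tilde X^w_I=\int(g-\tilde g)\,dX^j+\int\tilde g\,d(X^j-\tilde X^j).
\]
Since $\al_j+\ga_j-\frac12>\delta$ and $|\pi|^\delta\le\ep$, Lemma \ref{lem:grid} bounds the $L^2$ norms
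in $\theta_j$ as follows:
\begin{align*}
|Z^{w,0}_I|_{L^2(\Theta)}&\le K\bar\omega^{|w|-\al_j}\ell^{\al_j},\\
|Z^{w,1}_I|_{L^2(\Theta)}&\le K\bar\omega^{|w|-\al_j-\delta}\ell^{\al_j}
+K\bar\omega^{|w|-\al_j}\ell^{\al_j-\delta}.
\end{align*}
For small $\eta$, the exponent $q=(1+\eta)/|w|_e$ satisfies $q\le2$ and $q(|w|-\al_j)\le1$, because
$\delta<\al_j$. Raise the two bounds to the power $q$ and integrate over the other clocks. Jensen's
inequality and $\mE\bar\omega\le K\ell$ give (c), and hence \eqref{eq:poly}.

\step4{Conclusion}
The $\varphi_i$ are finite and atomless, so $\ep\to0$ with $|\pi|$. This proves (i). In the H\"older case,
take $\varphi_i$ to be a multiple of Lebesgue measure on the fixed interval, so that
$\ep\le K|\pi|^\delta$. The dyadic statement follows from the Borel--Cantelli lemma applied with a
slightly larger $\delta$.
\end{proof}

\subsection{Self-similar processes}

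\begin{cor}\label{cor:ss}
Let $x_1,\dots,x_m$ be independent real self-similar processes on $\RR$ with stationary increments.
Suppose that their paths are continuous with locally finite $1/\al_i$-variation, and that $\si>\frac12$.
Then the lifts $S(x^\pi)$ of the polygonal interpolations of $x=(x_1,\dots,x_m)$ on $[0,1]$ converge in
probability for $d_p$, along deterministic partitions with $|\pi|\to0$. If the paths are locally
$\al_i$-H\"older, the dyadic rate of Theorem \ref{thm:poly}(ii) holds almost surely.
\end{cor}

\begin{proof}
Stop the paths outside $[-2\Lambda,2\Lambda]$, which does not affect $X^\theta$ for $\theta\in\Theta^m$.
Let $H_i$ be the index of self-similarity of $x_i$. Multiplying the $i$-th coordinate of $X^\theta$ by
$\la_i^{-H_i}$ changes $d_p$ by a bounded factor. For every $\theta$, it produces a process whose
increments have the same law as those of $x$. Hence, with $\mE$ the expectation over $x$,
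\[
\mE\big[1\wedge d_p(S(x^\pi),S(x^{\pi'}))\big]
\le K\,\mE\int_{\Theta^m}1\wedge d_p(S(X^{\theta,\pi}),S(X^{\theta,\pi'}))\,d\theta .
\]
The right side tends to zero by Theorem \ref{thm:poly}(i) and dominated convergence. In the H\"older case,
apply the same identity in law and Fubini's theorem to the event that successive dyadic lifts are at
distance $O(2^{-n\delta})$.
\end{proof}

\section{Exceptional speeds}\label{sec:exc}

\subsection{Upper bound}

\begin{proof}[Proof of Theorem \ref{thm:exc}(i)]
Let $E_\Lambda$ be the set of $\la\in[\Lambda^{-1},\Lambda]^m$ for which convergence fails on a set of
shifts of positive measure in $[-\Lambda,\Lambda]^m$. These sets are Borel and increase to $E$. Suppose
that $\dim_HE>m+1-2\si$. Then $\dim_HE_\Lambda>m-1+\kappa$ for some $\Lambda$ and some
$\kappa\in(2-2\si,1)$.

Frostman's lemma gives a probability $\mu$ on $E_\Lambda$ for which balls of radius $r$ have mass at most
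$Kr^{m-1+\kappa}$. For $r\le1$, the part of the cube within distance $r$ of a hyperplane is covered by
$Kr^{1-m}$ such balls. So Hypothesis \ref{hyp:mu} holds. Since $\si-1+\frac\kappa2>0$,
Proposition \ref{prop:stab} applies for small $\delta$. Together with Lemma \ref{lem:close}(i), it gives
\[
\sum_n\mE\,d_p(S(X^{n+1,\theta}),S(X^{n,\theta}))^c
\le K\sum_nd_\infty(\bx^{n+1},\bx^n)^{c\delta/N}<\infty .
\]
As $c\le1$, the lifts converge for $\mu$-almost every $\la$ and almost all shifts in
$[-\Lambda,\Lambda]^m$. This contradicts $\mu(E_\Lambda)=1$.
\end{proof}

\subsection{Resonant examples}

We need two classical results. First, there are signs $\epsilon_k=\pm1$ such that
$|\sum_{k\le M}\epsilon_ke^{ikt}|\le K\sqrt M$ for all $M$ and $t$ \cite{Ru}. The polynomials
\[
P_M(t)=M^{-1/2}\sum_{k=M}^{2M}\epsilon_k\cos(kt)
\]
are therefore uniformly bounded, and $|P_M'|\le KM$ by Bernstein's inequality.

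Second, let $0<\kappa\le1$, and let the integers $M_j\ge2$ satisfy
$M_{j+1}\ge\max(M_j^j,4M_j^{1/\kappa})$. Then the set
\[
F=\Big\{\rho\in[1,2]:\ \operatorname{dist}(\rho,M_j^{-1}\ZZ)\le\tfrac12M_j^{-1/\kappa}
\text{ for all }j\Big\}
\]
has Hausdorff dimension $\kappa$ if $\kappa<1$ \cite[Example 4.7]{Fa2}. It equals $[1,2]$ if $\kappa=1$.

\begin{proof}[Proof of Theorem \ref{thm:exc}(ii) and (iii)]
We may assume that $\si=\al_1+\al_2$. We use one coordinate in each of the first two blocks and set all
other coordinates to zero. If $\si<\frac12$, we increase $\al_1$ until $\al_1+\al_2=\frac12$, which only
makes the example more regular. Put $\kappa=2(1-\al_1-\al_2)\in(0,1]$.

\step1{Construction}
Set $L_j=\lfloor M_j^{1/\kappa-1}\rfloor$ and $Q_j=L_jM_j$, so that
$\frac12M_j^{1/\kappa}\le Q_j\le M_j^{1/\kappa}$. Define
\[
f_j(t)=Q_j^{-\al_1}P_{M_j}(L_jt),\qquad g_j(t)=Q_j^{-\al_2}\sin(Q_jt).
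\]
Let $x_1^n=\sum_{j\le n}f_j$ and $x_2^n=\sum_{j\le n}g_j$, stopped outside $[-11,11]$. We have
$|f_j|\le KQ_j^{-\al_1}$ and $|f_j'|\le KQ_j^{1-\al_1}$, with the analogous bounds for $g_j$, and
$Q_{j+1}\ge4Q_j$. Hence $x^n_i$ is $\al_i$-H\"older uniformly in $n$, and the sequence is fast.

\step2{The resonant term}
Take $\la_1\in[1,2]$, $\la_2/\la_1\in F$ and $(u_1,u_2)\in[0,2\pi]^2$. The clocks then map $[0,1]$ into
$[0,11]$. Let $\mathcal A_n$ be the coordinate of $S(X^{n,\theta})$ on $[0,1]$ indexed by the word $12$.
Expanding by bilinearity, and integrating by parts in the term that pairs $x_1^{n-1}$ with $g_n$, we get
\[
\mathcal A_n-\mathcal A_{n-1}=T_n+O\big(Q_{n-1}Q_n^{-\al_1\wedge\al_2}\big),\qquad
T_n=\int_0^1f_n(\theta_1(t))\,d_tg_n(\theta_2(t)).
\]
The error tends to zero uniformly, by the growth of $M_n$. Dropping the index $n$ from $M,L,Q$,
\[
T_n=\la_2\,Q^{\kappa/2}M^{-1/2}\sum_{k=M}^{2M}\epsilon_k
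\int_0^1\cos\big(kL(\la_1t+u_1)\big)\cos\big(Q(\la_2t+u_2)\big)\,dt .
\]
The factor before the sum lies in $[\frac12,4]$.

As a function of $(u_1,u_2)$, $T_n$ is a trigonometric polynomial with frequencies $(\pm kL,\pm Q)$. The
moduli of its coefficients are comparable to $|\sin(\zeta/2)/(\zeta/2)|$, where $\zeta=kL\la_1\pm Q\la_2$.
The points $kL\la_1$ are $1$-separated, so the coefficients are bounded in $\ell^{4/3}$. The
Hausdorff--Young inequality gives $|T_n|_{L^4}\le K$.

On the other hand, let $k\in[M,2M]$ be an integer nearest to $M\la_2/\la_1$. By the definition of $F$,
\[
|kL\la_1-Q\la_2|=\la_1Q\Big|\frac kM-\frac{\la_2}{\la_1}\Big|\le1 .
\]
One coefficient is thus bounded below, and $|T_n|_{L^2}\ge c$.

\step3{Conclusion}
By the Paley--Zygmund inequality, for all large $n$ we have $|\mathcal A_n-\mathcal A_{n-1}|\ge c$ on a set
of shifts of measure at least $c$. This holds uniformly over the speeds considered. So $\mathcal A_n$ is not
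Cauchy in measure in the shifts, and
\[
E\supset\{\la\in(0,\infty)^m:\ \la_1\in[1,2],\ \la_2/\la_1\in F\}.
\]
This set has dimension at least $m-1+\kappa$. Together with part (i), this proves (ii). When $\kappa=1$ the
set has nonempty interior, and integrating the uniform bound over the speeds proves (iii).
\end{proof}

\end{document}
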